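\documentclass[a4paper]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\def\eps{{\varepsilon}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}

\title{On overlays of lower envelopes and related problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that, in every fixed dimension $d$, the overlay of any constant number of minimization diagrams of $n$ ``simple'' $d$-variate functions (i.e., semi-algebraic functions of bounded description complexity) has complexity $O(n^d\log^c n)$, for a constant $c$. This settles the overlay conjecture, which asks for the bound $O(n^{d+\eps})$ and was known for $d\le 3$. The result is new even for a single lower envelope, where it improves the $O(n^{d+\eps})$ bounds of Halperin and Sharir and of Sharir from 1994. It also holds for the region between two envelopes. In addition, we give a data structure of size $O(n^{d+\eps})$ that finds the lowest function at a query point in $O(\log n)$ time. We apply these results to low-interference networks of sensors that move with several degrees of freedom, to hyperplane transversals, and to minimum-width cylindrical shells. The proofs combine polynomial partitioning with a Helly-type theorem.
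\end{abstract}

\section{Introduction}
Suppose that each of several moving clients is served by its nearest facility. How many different assignments of clients to facilities can occur? De Carufel et al.~\cite{source} met this question when they designed networks of moving sensors with low interference. The facility serving one client is read off the lower envelope of its distance functions. When time is the only parameter, Davenport--Schinzel sequences show that each envelope has a near-linear number of breakpoints, and one simply adds these numbers.

If the motion has $d\geq 2$ degrees of freedom, both steps become hard. Each envelope now induces a subdivision of $\R^d$, called its \emph{minimization diagram}, and the assignments are determined by the \emph{overlay} of these subdivisions. For one diagram of $n$ functions, the best general bound has been $O(n^{d+\eps})$ since 1994~\cite{HS,Sharir}. The \emph{overlay conjecture} asserts that the same bound holds for the overlay of two diagrams. It was proved for $d=2$ in 1996~\cite{ASS} and for $d=3$ in 2003~\cite{KS03}. To our knowledge it has been open for every $d\geq4$.

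Our main result is the bound $O(n^d\log^c n)$, for every $d$ and for any constant number of diagrams. Thus the conjecture holds, and the factor $n^\eps$ can be replaced by a polylogarithmic one, for overlays and for single envelopes alike. More generally, $k$ diagrams of $m$ functions each have an overlay with $O(k^dm^d\log^c m)$ faces. These bounds are optimal up to the logarithmic factor.

The proof rests on the following observation. Two functions that both reach the envelope over a connected region must change order, or tie, in that region. So if two functions appear over the same cells of a partition of $\R^d$, then one algebraic surface of bounded degree passes through all these cells. When there are many more functions than cells, almost every function has such a partner. Hence the region where a typical function is lowest, however complicated it is, meets the partition as sparsely as an algebraic surface does. This allows us to use polynomial partitioning in the $d$-dimensional domain of the functions, rather than in the $(d+1)$-dimensional space of their graphs.

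Section~\ref{sec-prelim} contains definitions, earlier results and the tools that we quote. Section~\ref{sec-patterns} proves the main counting theorem, and Section~\ref{sec-overlay} derives the bounds on overlays. The data structure is built in Section~\ref{sec-balanced}. We return to moving sensors in Section~\ref{sec-interference}, give two further applications in Section~\ref{sec-other}, and close with open questions in Section~\ref{sec-conclusion}.

\section{Preliminaries and Previous Work}\label{sec-prelim}
A semi-algebraic set has \emph{description complexity} at most $s$ if it is a Boolean combination of at most $s$ polynomial equations and inequalities of degree at most $s$. The description complexity of a function $f\colon\R^d\to\R\cup\{+\infty\}$ is that of the graph of its finite part. The value $+\infty$ accommodates partially defined functions. Throughout, $d\geq1$ and $s$ are constants, and implied constants may depend on them.

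\begin{definition}[patterns and overlays]
A \emph{system} $\F=(F_1,\ldots,F_k)$ consists of $k$ finite families of labelled functions on $\R^d$, each of description complexity at most $s$. Let $M_i(x)$ be the set of members of $F_i$ that attain $\min_{f\in F_i}f(x)$. The \emph{pattern} of $x$ is $M(x)=M_1(x)\cup\cdots\cup M_k(x)$. A \emph{face} of the \emph{overlay} of $\F$ is a connected component of a set of the form $\{x\colon M(x)=M\}$. For $k=1$ the overlay is the minimization diagram of $F_1$.
\end{definition}

A system is in \emph{general position} if its functions are real-valued and continuous, and
\[
\sum_{i=1}^k\bigl(|M_i(x)|-1\bigr)\le d\qquad\text{for all }x\in\R^d .
\]
We make this customary assumption when we count faces. We do not need it when we count patterns, or in the algorithms.

\subsection*{Envelopes and overlays}
For $d=1$, a lower envelope has at most $\lambda_{s'}(n)$ pieces. Here $\lambda_{s'}(n)$ is the near-linear maximum length of a Davenport--Schinzel sequence of a suitable constant order $s'$~\cite{SA,Nivasch}. Halperin and Sharir~\cite{HS} proved the bound $O(n^{2+\eps})$ for $d=2$, and Sharir~\cite{Sharir} proved $O(n^{d+\eps})$ for all $d$. The conjectured bound is $O(n^{d-1}\lambda_{s'}(n))$. Already for simplices the complexity can be $\Omega(n^d\alpha(n))$, where $\alpha$ is the inverse Ackermann function; see~\cite{SA}.

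Agarwal, Schwarzkopf and Sharir~\cite{ASS} bounded the overlay of two diagrams by $O(n^{2+\eps})$ for $d=2$. Koltun and Sharir~\cite{KS03} obtained $O(n^{3+\eps})$ for $d=3$. For larger $d$ they embedded the overlay in a single diagram of higher dimension~\cite{KS09}, which gives $O(n^{d+1+\eps})$ for two diagrams.

\subsection*{Polynomial partitions and transversals}
We use quantifier elimination, cylindrical decomposition and triangulation of semi-algebraic sets. Each of them turns an input of bounded description complexity into an output of bounded description complexity~\cite{BPR}. In particular, for any two functions $f,g$ of a system there is a set $Q_{fg}$ of $O(1)$ nonzero polynomials of degree $O(1)$ whose signs at $x$ determine how $f$ and $g$ \emph{compare} at $x$, that is, which of $f(x)<g(x)$, $f(x)=g(x)$ and $f(x)>g(x)$ holds.

The \emph{cells} of a nonzero polynomial $P$ on $\R^d$ are the connected components of $\{P\neq0\}$.

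\begin{theorem}[polynomial partitioning]\label{thm-partition}
Let $\delta\geq1$ be an integer.
\begin{enumerate}
\item[(a)] For every finite $W\subset\R^d$ there is a nonzero polynomial of degree at most $\delta$, each of whose cells contains $O(|W|/\delta^d)$ points of $W$~\cite{GK}.
\item[(b)] Every nonzero polynomial of degree at most $\delta$ has $O(\delta^d)$ cells~\cite{Warren}.
\item[(c)] The zero set of a nonzero polynomial of bounded degree meets $O(\delta^{d-1})$ of these cells~\cite{BB,ST}.
\end{enumerate}
\end{theorem}

We also need the case $p=q=D+1$ of the $(p,q)$-theorem for hyperplane transversals.

\begin{theorem}[Alon and Kalai~\cite{AK}]\label{thm-AK}
For every $D$ there is a number $K$ with the following property. Consider a finite family of at least $D+1$ compact convex sets in $\R^D$, every $D+1$ of which are met by a common hyperplane. Then some $K$ hyperplanes together meet all the sets.
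\end{theorem}

\section{Patterns of minimizers}\label{sec-patterns}
This section is devoted to the following theorem. It allows partial functions, discontinuities and arbitrary ties.

\begin{theorem}\label{thm-patterns}
For all constants $d,s,k$ there is a constant $c$ such that every system with $k$ families and $n\geq2$ functions in total has $O(n^d\log^c n)$ patterns.
\end{theorem}

The proof uses two lemmas. Fix a constant $b\geq 1$. Call a set of cells of a polynomial \emph{thin} if some nonzero polynomial of degree at most $b$ has a zero in each of them. Subsets of thin sets are thin. By Theorem~\ref{thm-partition}(c), a thin set of cells of a polynomial of degree at most $\delta$ has $O(\delta^{d-1})$ members.

\begin{lemma}\label{lem-thin}
There is a constant $E=E(d,b)\geq2$ for which the following holds. Let $P$ be a nonzero polynomial of degree at most $\delta$. Let $A_1,\ldots,A_N$ be sets of cells of $P$ such that $A_i\cap A_j$ is thin whenever $i\neq j$. Then
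\[
\sum_{i=1}^N|A_i|=O\bigl(N\delta^{d-1}+\delta^E\bigr).
\]
\end{lemma}
\begin{proof}
Let $D=\binom{d+b}{d}-1$, and let $v\colon\R^d\to\R^D$ list the nonconstant monomials of degree at most $b$. The preimages under $v$ of hyperplanes are exactly the zero sets of nonconstant polynomials of degree at most $b$. Let $L=O(\delta^d)$ be the number of cells of $P$.

Call an index $i$ \emph{exceptional} if $A_i$ contains a set of $D+1$ cells that is not thin. Such a set cannot lie in any other $A_j$. Hence there are at most $L^{D+1}$ exceptional indices, and they contribute at most $L^{D+2}$ to the sum. We put $E=d(D+2)$.

It remains to show that $|A_i|=O(\delta^{d-1})$ when $i$ is not exceptional. We may assume that $|A_i|\geq D+1$. For every $D+1$ cells of $A_i$, choose a polynomial showing that they are thin, and mark one of its zeros in each of them. For $\Delta\in A_i$, let $\widehat\Delta$ be the convex hull of the images under $v$ of the points marked in $\Delta$. Every $D+1$ of the polytopes $\widehat\Delta$ are met by a hyperplane. By Theorem~\ref{thm-AK}, some $K$ hyperplanes meet all of them.

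If a hyperplane meets $\widehat\Delta$, then its polynomial is nonnegative at some point of $\Delta$ and nonpositive at some point of $\Delta$. Since $\Delta$ is connected, the polynomial has a zero in $\Delta$. Thus $A_i$ is a union of $K$ thin sets, as required.
\end{proof}

For $d=1$ the cells are intervals, and the count of exceptional indices is a familiar pigeonhole argument for Davenport--Schinzel sequences that are divided into blocks; see, e.g., \cite{Nivasch}.

The second lemma will let us move points away from the zero set of a partitioning polynomial, even when their patterns occur only on sets of lower dimension.

\begin{lemma}\label{lem-stable}
There is a constant $b=b(d,s)$ with the following property. For every nonempty finite set $W\subset\R^d$ and any two functions $f,g$ of a system, there is a polynomial $h_{fg}$ of degree at most $b$, with no zero in $W$, such that $f$ and $g$ compare in the same way at any two points of $W$ in the same cell of $h_{fg}$.
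\end{lemma}
\begin{proof}
Choose $\eta>0$ smaller than every nonzero value $|q(x)|$ with $q\in Q_{fg}$ and $x\in W$. Put $h_{fg}=\prod_{q\in Q_{fg}}(q^2-\eta^2)$. This polynomial has no zero in $W$. On each of its cells, every $q\in Q_{fg}$ stays in one of the intervals $(-\infty,-\eta)$, $(-\eta,\eta)$ and $(\eta,\infty)$. At a point of $W$, this interval determines the sign of $q$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-patterns}]
For real $n\geq1$, let $\Phi(n)$ be the largest number of patterns of a system with at most $k$ families and at most $n$ functions. Take $b$ from Lemma~\ref{lem-stable} and $E$ from Lemma~\ref{lem-thin}, and put $\gamma=1/E$. We show that, for a constant $A\geq 2$,
\begin{equation}\label{eq-rec}
\Phi(n)\le A\,n^{d\gamma}\,\Phi\bigl(A\,n^{1-\gamma}\bigr).
\end{equation}

\emph{The partition.}
Take a system with $\Phi(n)$ patterns, and let $W$ contain one point for each pattern. Fix the polynomials $h_{fg}$ of Lemma~\ref{lem-stable}. For every $x\in W$ choose a nearby point $\tilde x$ that lies in the same cell as $x$ of every $h_{fg}$. These conditions are open, so we can also make all the coordinates of all the points $\tilde x$ algebraically independent over $\mathbb{Q}$.

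Let $\delta=\lceil n^\gamma\rceil$, and let $P$ be the polynomial that Theorem~\ref{thm-partition}(a) provides for the points $\tilde x$. Fewer than $\binom{\delta+d}{d}=O(\delta^d)$ of these points are zeros of $P$. Indeed, for any $\binom{\delta+d}{d}$ of them, the matrix of the values of all monomials of degree at most $\delta$ is nonsingular, since its determinant is a nonzero integer polynomial in their coordinates. For a cell $\Delta$ of $P$, put $W_\Delta=\{x\in W\colon\tilde x\in\Delta\}$. Then $|W_\Delta|=O(|W|/\delta^d)$.

\emph{The subsystems.}
Define the \emph{trace} of a function $f$ in $\Delta$ as $\{x\in W_\Delta\colon f\in M(x)\}$. In each family, keep exactly one function for every nonempty trace that occurs in that family. This gives a subsystem $\F_\Delta$ with, say, $n_\Delta$ functions.

At each $x\in W_\Delta$, every family retains one of its minimizers. So the pattern of $x$ in $\F_\Delta$ consists of the kept members of $M(x)$. Any two points of $W_\Delta$ have different patterns in the original system, so some trace contains exactly one of them, and a function with this trace is kept. Their patterns in $\F_\Delta$ therefore differ as well. Thus, if $W_\Delta$ is nonempty,
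\begin{equation}\label{eq-sub}
|W_\Delta|\le\Phi(n_\Delta).
\end{equation}

\emph{The total size of the subsystems.}
Suppose that two functions $f\ne g$ of one family are both kept in $\Delta$. We claim that $h_{fg}$ has a zero in $\Delta$. Otherwise $\Delta$ lies in one cell of $h_{fg}$, and so does $W_\Delta$. Then $f$ and $g$ compare in the same way throughout $W_\Delta$. Both traces are nonempty, so $f\le g$ at some point of $W_\Delta$ and $g\le f$ at some point of $W_\Delta$. Hence $f=g$ on $W_\Delta$. The two traces are then equal, which contradicts the choice of $\F_\Delta$.

Let $A_f$ be the set of cells in which $f$ is kept. By the claim, the sets $A_f$ of one family have thin pairwise intersections. We apply Lemma~\ref{lem-thin} to each family. Since $\delta^E=O(n)$, we get
\[
\sum_\Delta n_\Delta=\sum_f|A_f|=O(n\delta^{d-1}+k\delta^E)=O(n\delta^{d-1}).
\]

\emph{The recurrence.}
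It follows that $\sum_\Delta|W_\Delta|\,n_\Delta\le C|W|n/\delta$ for a constant $C\geq1$. So the cells with $n_\Delta>2Cn/\delta$ account for at most half of $W$. Every other point of $W$ either was moved to a zero of $P$, or belongs to one of $O(\delta^d)$ sets $W_\Delta$ with $n_\Delta\le2Cn/\delta$. By~\eqref{eq-sub},
\[
|W|/2\le O(\delta^d)+O(\delta^d)\,\Phi(2Cn/\delta).
\]
This proves~\eqref{eq-rec}.

Finally, put $\psi(n)=\Phi(n)/n^d$. Then~\eqref{eq-rec} reads $\psi(n)\le A^{d+1}\psi(An^{1-\gamma})$. For $n$ above a constant we have $An^{1-\gamma}\le n^{1-\gamma/2}$, so $O(\log\log n)$ iterations bring the argument below that constant, where $\psi$ is bounded. Therefore $\psi(n)=O(\log^c n)$ for a constant $c$.
\end{proof}

The theorem extends from the lowest functions to the few lowest ones.

\begin{corollary}\label{cor-shallow}
Let $k$ and $q$ be constants. In a system with $k$ families and $n\geq2$ functions, the number of sets of size at most $q$ of the form $\bigcup_{i}\{f\in F_i\colon f(x)\le z_i\}$, with $x\in\R^d$ and $z_1,\ldots,z_k\in\R$, is $O(n^d\log^c n)$ for a constant $c$.
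\end{corollary}
\begin{proof}
Split each family at random into $q$ subfamilies. With probability at least $q!/q^q$, the members of a given set fall into different subfamilies. In that case each member is the only minimizer of its subfamily at $x$. The set is then determined by a pattern of the new system and a choice among its $kq$ subfamilies. Apply Theorem~\ref{thm-patterns} to a splitting for which this happens to a constant fraction of the sets.
\end{proof}

\paragraph{Remark}
Corollary~\ref{cor-shallow} covers the setting of closed surface patches in~\cite{HS,Sharir}. Under the general position assumptions made there, a vertex of the minimization diagram is determined, up to $O(1)$ choices, by at most $d+1$ patches. These are all the patches that pass through or below a certain point over the vertex. So there are $O(n^d\log^c n)$ vertices.

\section{Overlays in any dimension}\label{sec-overlay}
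One pattern can occur on many faces. We now count the faces themselves, and we no longer require the number of families to be constant.

\begin{theorem}\label{thm-overlay}
Consider a system in general position with $k$ families, each of at most $m$ functions, where $m\geq2$. Its overlay has $O(k^dm^d\log^c m)$ faces. The exponent $c$ and the implied constant depend only on $d$ and $s$.
\end{theorem}
\begin{proof}
Define the \emph{tie set} $T(x)$ as the union of those $M_i(x)$ that have at least two elements. By general position, it involves at most $d$ families and at most $2d$ functions. A nonempty tie set is a pattern of the system formed by the families that it involves. Hence, by Theorem~\ref{thm-patterns}, there are $O(k^dm^d\log^c m)$ tie sets. We charge $O(1)$ faces to each of them.

Identify $\R^d$ semi-algebraically with an open ball. For each tie set $T$, triangulate the closed ball with $O(1)$ simplices so that $\R^d$ is a union of open simplices, on each of which any two functions of $T$ compare in a fixed way. Below, all simplices are open and closures are taken in $\R^d$. If a simplex $\sigma$ meets the closure of a simplex $\tau$, then $\sigma\subseteq\overline\tau$, and every point of $\sigma$ has arbitrarily small open neighborhoods whose intersection with $\tau$ is connected.

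By continuity, $M(z)\subseteq M(y)$ for all $z$ close enough to a given point $y$. So, near $y$, the pattern of a point is determined by its simplex in the triangulation for $T(y)$.

Let $\varphi$ be a face. Choose $x\in\overline\varphi$ such that $M=M(x)$ is maximal under inclusion, and put $T=T(x)$. In the triangulation for $T$, let $\sigma$ be the simplex containing $x$, and let $\tau$ be a simplex with $x\in\overline{\tau\cap\varphi}$. Consider
\[
Y=\{y\in\sigma\colon y\in\overline{\tau\cap\varphi}\ \text{ and }\ M(y)=M\}.
\]
This set contains $x$. It is closed in $\sigma$, because a limit point $y$ of $Y$ lies in $\overline\varphi$ and has $M(y)\supseteq M$, so that $M(y)=M$ by maximality.

The set $Y$ is also open in $\sigma$. Given $y\in Y$, take a small open neighborhood $U$ of $y$ for which $U\cap\tau$ is connected. The pattern is constant on $U\cap\tau$, and this set meets $\varphi$, so $U\cap\tau\subseteq\varphi$. The pattern equals $M$ on $U\cap\sigma$, and $U\cap\sigma\subseteq\overline{U\cap\tau}$. Hence $U\cap\sigma\subseteq Y$.

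It follows that $Y=\sigma$. By the last paragraph, for every $y\in\sigma$ the face $\varphi$ contains all points of $\tau$ close enough to $y$. As faces are disjoint, the triple $(T,\sigma,\tau)$ determines $\varphi$.
\end{proof}

Taking $k=1$ gives the new bound for lower envelopes, and taking $k=2$ proves the overlay conjecture. For $k\geq d$, diagrams that consist of $m$ parallel slabs each, in generic directions, have an overlay with $\Omega(k^dm^d)$ faces.

\begin{corollary}\label{cor-strict}
Consider a system of continuous real-valued functions with $k$ families, each of at most $m$ functions, where $m\geq2$. It has $O(k^dm^d\log^c m)$ patterns in which every family has a unique minimizer.
\end{corollary}
\begin{proof}
Add a constant $\eta_f$ to each function $f$. All the patterns in question persist if the constants are small. If the new system is not in general position, then at some $x$ we have $f(x)-g(x)=\eta_g-\eta_f$ for $d+1$ pairs $\{f,g\}$ that form a forest. As $x$ varies, the vector of left sides ranges over a semi-algebraic subset of $\R^{d+1}$ of dimension at most $d$. The vector of right sides is a surjective linear function of the constants. So almost every choice of constants gives general position, and Theorem~\ref{thm-overlay} applies.
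\end{proof}

The \emph{sandwich region} of two families $F$ and $G$ is
\[
\Bigl\{(x,z)\in\R^{d+1}\colon \max_{g\in G}g(x)\le z\le\min_{f\in F}f(x)\Bigr\}.
\]
Its faces are its maximal connected subsets whose points all lie on the same graphs.

\begin{corollary}\label{cor-sandwich}
If the system $(F,-G)$ has $n$ functions and is in general position, then the sandwich region has $O(n^d\log^c n)$ faces.
\end{corollary}
\begin{proof}
Refine the overlay of $(F,-G)$ by splitting each face into the maximal connected sets on which the sign of $\min F-\max G$ is constant. Repeat the proof of Theorem~\ref{thm-overlay} with $T(x)=M(x)$, which has at most $d+2$ elements. Use triangulations that also respect the sign of $f-g$ for all $f\in F$ and $g\in G$ with $f,-g\in T$. Near a point $y$, the simplex then determines both the pattern and the sign. So the refined overlay has $O(n^d\log^c n)$ faces. Over each of them, the sandwich region consists of at most three connected pieces (top, bottom and interior), and each piece lies in one face of the region.
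\end{proof}

\section{Balanced partitions for minimization diagrams}\label{sec-balanced}
We turn to the problem of finding the lowest function at a query point. It includes nearest-neighbor search among semi-algebraic sites under semi-algebraic distances. For $d\le3$, polylogarithmic query time is possible with $O(n^{d+\eps})$ storage~\cite{AAS97,AES}. For general $d$, vertical ray shooting among the graphs uses $O(n^{d+1+\eps})$ storage~\cite{AAEZ}.

Order each family, and call its first minimizer at $x$ its \emph{winner} at $x$. As usual, we work in the model in which an operation on semi-algebraic sets of bounded description complexity takes constant time.

\begin{theorem}\label{thm-query}
Let $k$ and $\eps>0$ be constants. A system with $k$ families and $n$ functions can be preprocessed in $O(n^{d+\eps})$ expected time into a structure of size $O(n^{d+\eps})$ that reports the winners at any point of $\R^d$ in $O(\log n)$ time.
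\end{theorem}

In Section~\ref{sec-patterns} the subsystems were small on average. Now all of them must be small. To achieve this, we combine Lemma~\ref{lem-thin} with Guth's method for partitioning varieties~\cite{Guth}, and we compute the partition from a sample as Agarwal et al.~\cite{AAEZ} do. Guth's method is based on the following topological statement.

\begin{theorem}[Guth~\cite{Guth}]\label{thm-Guth}
Let $X=S_1\times\cdots\times S_j$, where $S_i$ is a sphere of dimension $2^{i-1}$. For every nonempty $I\subseteq\{1,\ldots,j\}$, let $\phi_I\colon X\to\R$ be continuous. Suppose that the antipodal map of $S_i$ changes the sign of $\phi_I$ when $i\in I$, and leaves $\phi_I$ unchanged otherwise. Then the functions $\phi_I$ have a common zero.
\end{theorem}

For polynomials $P_1,\ldots,P_j$ and $w\in\{-1,1\}^j$, write $O_w=\{x\colon w_iP_i(x)>0\text{ for all }i\}$.

\begin{lemma}\label{lem-balanced}
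There is a constant $C=C(d,s,k)$ such that the following holds for every constant $r=2^j\geq 2$ and all sufficiently large $n$. Given a system with $k$ families and $n$ functions, one can compute, in $O(n)$ expected time, nonzero polynomials $P_1,\ldots,P_j$ of degree $O(r^{1/d})$ and, for every $w$, a list of at most $Cn/r^{1/d}$ functions that contains the winners at every point of $O_w$.
\end{lemma}
\begin{proof}
Let $S_i$ be the unit sphere in a $(2^{i-1}+1)$-dimensional space of polynomials of degree $O(2^{i/d})$. For $\mathbf P=(P_1,\ldots,P_j)\in X$, the product $P=P_1\cdots P_j$ is nonzero and has degree at most $\delta$, for an integer $\delta=\Theta(r^{1/d})$. Let $b\geq1$ bound the degrees of the products $\prod_{q\in Q_{fg}}q$, and take $E$ from Lemma~\ref{lem-thin}.

Cut each family into groups of at most $\delta^E$ functions, using at most $n/\delta^E+k$ groups in all. Let $U_f$ be the set of points at which $f$ is the winner of its own group. It contains every point at which $f$ is the winner of its family, and its description complexity is bounded in terms of $r$. The list for $w$ will consist of the functions $f$ for which $U_f$ meets $O_w$. Let $N_w(\mathbf P)$ be their number.

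If $f\neq g$ are in one group and both $U_f$ and $U_g$ meet a cell of $P$, then $f$ and $g$ do not compare in a fixed way on that cell. So $\prod_{q\in Q_{fg}}q$ has a zero there. Lemma~\ref{lem-thin} thus applies to each group. The sets $O_w$ are disjoint unions of cells. Hence, for $n\geq\delta^E$ and \emph{every} $\mathbf P\in X$,
\begin{equation}\label{eq-average}
\frac1r\sum_wN_w(\mathbf P)=\frac1r\,O\bigl(n\delta^{d-1}+(n/\delta^E+k)\delta^E\bigr)\le \frac{C_0n}{\delta},
\end{equation}
where $C_0$ does not depend on $r$.

Next we find a tuple for which every $N_w$ obeys this bound. Define
\[
\mu_{f,w}(\mathbf P)=\sup_{x\in U_f}\frac{\max\{0,\min_iw_iP_i(x)\}}{(1+\|x\|)^\delta},
\]
with the value $0$ if $U_f$ is empty. The quotient is Lipschitz in $\mathbf P$, uniformly in $x$, so $\mu_{f,w}$ is continuous. It is positive exactly when $U_f$ meets $O_w$. For $\eta>0$ put
\[
G_w=\sum_f\min\{1,\mu_{f,w}/\eta\}\le N_w
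\qquad\text{and}\qquad
\phi_I=\sum_w\Bigl(\prod_{i\in I}w_i\Bigr)G_w .
\]
Negating $P_i$ has the same effect on $G_w$ as negating $w_i$. So Theorem~\ref{thm-Guth} gives a common zero $\mathbf P^\eta$ of the functions $\phi_I$. There, all the nonconstant Fourier coefficients of $w\mapsto G_w$ vanish. The values $G_w$ are therefore equal, and by~\eqref{eq-average} they are at most $C_0n/\delta$. Let $\eta\to0$ along a sequence for which $\mathbf P^\eta$ converges to some $\mathbf P\in X$. If $\mu_{f,w}(\mathbf P)>0$, then the term of $f$ in $G_w(\mathbf P^\eta)$ is eventually $1$. Hence $N_w(\mathbf P)\le C_0n/\delta$ for all $w$.

It remains to compute such a tuple. Whether $U_f$ meets $O_w$ is a semi-algebraic condition of bounded description complexity on $\mathbf P$ and on the coefficients that describe $U_f$. So the hypergraph of all possible lists has bounded VC-dimension~\cite{Matousek}. With probability at least $1/2$, a random sample of a constant number of functions is a $(1/\delta)$-approximation for it~\cite{VC}; that is, it estimates the relative size of every list to within $1/\delta$. In that case there is a tuple whose lists each contain at most a fraction $(C_0+1)/\delta$ of the sample. We find one in constant time by quantifier elimination, and its full lists have size at most $(C_0+2)n/\delta$. We compute the lists in linear time, and start again with a new sample if we find no tuple or if a list is too long.
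\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-query}]
We use induction on $d$, for all $s$ simultaneously. On a domain of dimension $0$ we just compute and store the winners, in $O(n)$ time.

Let $d\geq1$, and let $r$ be a large constant power of two. A system of constant size is stored explicitly. Otherwise we apply Lemma~\ref{lem-balanced}, and recurse on the list of every nonempty $O_w$. The recursive calls use the original functions on all of $\R^d$, so their description complexity does not grow.

A cylindrical decomposition splits the zero set of $P_1\cdots P_j$ into $O(1)$ pieces. Each piece is the image of some $\R^{d'}$, with $d'<d$, under a semi-algebraic homeomorphism of bounded description complexity. We compose the functions with this homeomorphism and build the structure of dimension $d'$.

The size and the expected construction time satisfy
\[
S(n)\le r\,S\bigl(Cn/r^{1/d}\bigr)+O(n^{d-1+\eps}+n).
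\]
If $C^{d+\eps}r^{-\eps/d}\le1/2$, then $S(n)=O(n^{d+\eps})$. A query spends constant time at a node. It then passes either to a list that is shorter by a constant factor, or to a structure of lower dimension. So it takes $O(\log n)$ time.
\end{proof}

\section{Low interference with several degrees of freedom}\label{sec-interference}
We now return to the setting of De Carufel et al.~\cite{source}. Fix a dimension $\ell$. We say that $n$ sensors in $\R^\ell$ \emph{move with $d$ degrees of freedom} if the position $p(t)$ of each sensor is a polynomial map of bounded degree in a common \emph{state} $t\in\R^d$.

In their network, which follows the static construction of Halld\'orsson and Tokuyama~\cite{HT}, a fixed set of sensors act as \emph{hubs} and transmit far enough to reach all sensors. Every other sensor transmits just far enough to reach its nearest hub. The network is thus connected. For $d=1$ they obtain interference $O(\sqrt{n\log n})$ with about $n^{3/2}$ changes. We extend this to every $d$.

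\begin{theorem}\label{thm-interference}
For any $n\geq2$ sensors that move with $d$ degrees of freedom, there is a set of $O(\sqrt{n\log n})$ hubs with the following properties. In every state, each point $q\in\R^\ell$ is reached by $O(\sqrt{n\log n})$ of the sensors not located at $q$. Over all states in which the nearest hubs are unique, there are $O(n^{3d/2}\log^c n)$ different assignments of sensors to hubs, for a constant $c$.
\end{theorem}
\begin{proof}
The first property is proved as in~\cite{source,HT}. Cover $\R^\ell$ by $O(1)$ circular cones with apex at the origin and opening angle less than $\pi/3$. For such a cone $\Gamma$, a state $t$, a point $q$ and a radius $\rho$, consider the set of sensors $p$ with $p(t)-q\in\Gamma$ and $0<\|p(t)-q\|\le\rho$. These sets form a hypergraph of bounded VC-dimension. By the $\eps$-net theorem~\cite{HW}, there are $O(\sqrt{n\log n})$ sensors that hit every hyperedge of size at least $\sqrt{n\log n}$. They are the hubs.

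Fix $t$, $q$ and $\Gamma$. Among the non-hubs in $q+\Gamma$ that reach $q$ and are not located at $q$, let $p$ be a farthest one from $q$. Put $\rho=\|p(t)-q\|$. By the choice of the angle, a hub in the corresponding hyperedge would be strictly closer to $p(t)$ than $q$ is. Then $p$ would not reach $q$. So this hyperedge contains no hub, and it has fewer than $\sqrt{n\log n}$ members. Summing over the cones and adding the hubs gives the first property.

For the second, give each non-hub $p$ the family of functions $\|p(t)-h(t)\|^2$, where $h$ ranges over the hubs. Apply Corollary~\ref{cor-strict} with $k\le n$ and $m=O(\sqrt{n\log n})$.
\end{proof}

\paragraph{Remark}
In the same way, $n$ clients and $m\geq2$ facilities that move with $d$ degrees of freedom give $O(n^dm^d\log^c m)$ assignments without ties. This answers our opening question up to the logarithmic factor. For the lower bound, fix the facilities on a line and split the clients into $d$ equal groups. Each coordinate of the state moves the clients of one group past all the facilities, one client after another. This yields $\Omega(n^dm^d)$ assignments.

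\section{Other Applications}\label{sec-other}
The following two problems have well-known reductions to overlays.

\subsection{Hyperplane transversals}
The hyperplane $y_\ell=u_1y_1+\cdots+u_{\ell-1}y_{\ell-1}+z$ meets a compact convex set $B\subset\R^\ell$ exactly when $z$ lies between the minimum and the maximum of $y_\ell-\sum_{i<\ell}u_iy_i$ over $B$. Both are continuous functions of $u\in\R^{\ell-1}$. So the non-vertical hyperplanes that meet all members of a family of such sets form a sandwich region. For semi-algebraic sets, the bound $O(n^{\ell-1+\eps})$ on its complexity was known for $\ell\le4$~\cite{ASS,KS03}. Corollary~\ref{cor-sandwich} gives the following.

\begin{corollary}
For every fixed $\ell\geq2$, the space of non-vertical hyperplane transversals of $n$ compact convex sets of bounded description complexity in $\R^\ell$ has $O(n^{\ell-1}\log^c n)$ faces, provided that the associated system is in general position.
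\end{corollary}

\subsection{Minimum-width cylindrical shells}
A cylindrical shell in $\R^3$ is the region between two coaxial circular cylinders, and its width is the difference of their radii. Agarwal, Aronov and Sharir~\cite{AAS01} compute the minimum width of a shell that contains $n$ given points in $O(n^5)$ time.

\begin{corollary}
Let $F$ and $G$ be families of $n$ real-valued functions of bounded description complexity on $\R^d$. Then $\inf_x\bigl(\max_{g\in G}g(x)-\min_{f\in F}f(x)\bigr)$ can be computed in $O(n^{d+\eps})$ expected time. In particular, the infimum of the widths of the cylindrical shells that contain $n$ given points in $\R^3$ can be computed in $O(n^{4+\eps})$ expected time.
\end{corollary}
\begin{proof}
Build the structure of Theorem~\ref{thm-query} for $(F,-G)$, with $\eps/2$ in place of $\eps$. The queries that end at a given leaf form an intersection of $O(\log n)$ semi-algebraic sets of bounded description complexity. The leaf stores $O(1)$ functions, which include the winners for these queries. In fixed dimension and degree, quantifier elimination takes time polynomial in the number of constraints~\cite{BPR}. So we can compute the infimum over each leaf in polylogarithmic time.

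For shells, cover the space of axes by three copies of $\R^4$. Let both $F$ and $G$ consist of the distances from the axis to the given points.
\end{proof}

\section{Conclusion}\label{sec-conclusion}
Up to a polylogarithmic factor, overlays of minimization diagrams in $\R^d$ obey the same worst-case bound as arrangements with one hypersurface per function, although their walls come from pairs of functions.

We have not proved the sharper conjecture that a lower envelope has complexity $O(n^{d-1}\lambda_{s'}(n))$. Our argument loses a constant factor in each of $O(\log\log n)$ rounds, and so the exponent $c$ depends on $d$ and $s$. Reaching an inverse-Ackermann factor by this route would seem to require partitions that remain efficient at many scales simultaneously. It would also be interesting to obtain a bound of $O(n^{d-1}\log^c n)$ for a single cell in an arrangement of $n$ surface patches in $\R^d$, where there is no common domain to partition.

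\end{document}
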